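\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\mt{\Lambda}
\def\ep{\epsilon}
\def\hh{{\cal H}}
\def\qq{{\cal Q}}
\def\LL{{\cal L}}
\def\osc{\operatorname{osc}}
\def\con{{\rm const}}
\def\endofproof{\ {\rule{6pt}{6pt}}\medskip}
\newcommand{\stm}[2]{\medskip\noindent{\sc #1.} {\it #2}\medskip}
\newcommand{\pf}[1]{\noindent{\it #1.}}

\begin{document}

\begin{center}
{\Large\bf Flatness, joint integrability and exponential mixing\\ of Axiom A flows}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\it Abstract.} We prove Dolgopyat's spectral estimates for all H\"older potentials on any basic set of a $C^\infty$ flow, in any dimension, unless the temporal distance function vanishes to infinite order. No pinching, regular distortion or regularity of holonomies is assumed. We then settle the remaining case for real-analytic flows on basic sets that are analytically dense in their stable and unstable manifolds, which is automatic in dimension three. Such a flow is exponentially mixing if and only if its strong laminations are not jointly integrable. For smooth horseshoes in any dimension we show that stable mixing is equivalent to stable exponential mixing.

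\section{Introduction}

Let $\phi_t$ be a $C^\infty$ flow on a Riemannian manifold $M$, and let $\mt$ be a {\it basic set}: a compact, transitive, locally maximal hyperbolic set without fixed points which is not a single orbit. A {\it rectangle} is a triple of points $z$, $x\in W^u_\ep(z)$, $y\in W^s_\ep(z)$ of $\mt$. Its {\it size} is $d(z,x)+d(z,y)$. Its {\it temporal distance} is the small number $\Delta$ for which $\phi_\Delta(W^s_{\rm loc}(x))$ meets $W^u_{\rm loc}(y)$. The flow is {\it jointly integrable} over $\mt$ if $\Delta=0$ for all sufficiently small rectangles.

An invariant measure $\nu$ is {\it exponentially mixing} if for every $\alpha\in(0,1]$ there are $C,c>0$ such that
$$\Big|\int A\cdot B\circ\phi_t\,d\nu-\int A\,d\nu\int B\,d\nu\Big|\le Ce^{-ct}\|A\|_{C^\alpha}\|B\|_{C^\alpha},\qquad t\ge0 .$$
Bowen and Ruelle \cite{BR} asked about this property for mixing Axiom A flows. It can fail \cite{R,P}: the classical counterexamples are suspensions with locally constant roof functions, and these are jointly integrable. We ask how far they are from being the only counterexamples. Our hypothesis is the following {\it non-flatness condition}.

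\stm{(NF)}{There exist $N$ and rectangles of arbitrarily small size $\rho>0$ with $|\Delta|\ge\rho^N$.}

If (NF) fails we call the flow {\it flat} over $\mt$. The condition concerns a single sequence of rectangles, and says nothing about their location or shape.

\stm{Theorem 1.1}{Let $\mt$ be a basic set of a $C^\infty$ flow satisfying {\rm (NF)}. Then:

{\rm (a)} the Ruelle operators of every H\"older potential on $\mt$ are eventually contracting, that is, they satisfy Dolgopyat's estimate $(\ref{ec})$;

{\rm (b)} the equilibrium state of every H\"older potential on $\mt$ is exponentially mixing;

{\rm (c)} if $h$ is the topological entropy, then for some $c<h$ the Ruelle zeta function of $\mt$ is analytic and non-zero in ${\rm Re}\,s>c$ apart from a simple pole at $h$, and the number of closed orbits in $\mt$ of period at most $T$ is ${\rm li}(e^{hT})+O(e^{cT})$.}

Even for an analytic flow, $\Delta$ is in general only a H\"older function on a fractal set, so it is not clear that flatness forces it to vanish. We prove that it does, under the following {\it density condition}.

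\stm{(Z)}{For every $z\in\mt$, no non-empty open subset of $\mt\cap W^u_\ep(z)$ lies in a proper analytic subset of $W^u_\ep(z)$, and the same holds for $W^s_\ep(z)$.}

Since these sets have no isolated points, (Z) always holds when $\dim M=3$.

\stm{Theorem 1.2}{Let $\mt$ be a basic set of a real-analytic flow satisfying {\rm (Z)}. If the flow is not jointly integrable over $\mt$, then all conclusions of Theorem 1.1 hold. If it is jointly integrable, then no equilibrium state of a H\"older potential on $\mt$ is exponentially mixing.}

Thus for analytic Axiom A flows on three-manifolds, locally constant roofs are the only obstruction to exponential mixing. For smooth horseshoes, (NF) is the exact condition for stability.

\stm{Theorem 1.3}{Let $\mt$ be a basic set of topological dimension one of a $C^\infty$ flow on a manifold of any dimension. The following are equivalent: {\rm (i)} {\rm (NF)} holds; {\rm (ii)} all $C^\infty$-close flows are topologically mixing on the continuation of $\mt$; {\rm (iii)} all $C^\infty$-close flows satisfy the conclusions of Theorem 1.1 there.}

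We do not classify the flat $C^\infty$ flows, and we do not know whether (Z) can be removed from Theorem 1.2.

Dolgopyat \cite{D} introduced the estimate (\ref{ec}) for Anosov flows with $C^1$ foliations. Exponential mixing is known for contact Anosov flows (Liverani \cite{L} for volume, Stoyanov \cite{St3} for all Gibbs measures) and for mixing $C^\infty$ Anosov flows in dimension three (Tsujii and Zhang \cite{TZ}). On fractal sets there are the results of Naud \cite{N} and the theorem of Stoyanov \cite{St1}. The latter assumes Lipschitz stable holonomies, a first-order non-integrability condition and regular distortion along unstable manifolds. Regular distortion is derived from pinching in \cite{St2}, which is our starting point. Field, Melbourne and T\"or\"ok \cite{FMT} studied the stability of mixing and of superpolynomial mixing. Leclerc \cite{Le} adapted the methods of \cite{TZ} to basic sets on surfaces.

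In \cite{St1,St2} a cylinder is measured by its diameter. We measure it instead by the largest temporal distance it carries. In section 3 we compare this quantity with the norm of a product of linear operators. In section 4 we show that it is at least exponentially large on every cylinder, by a higher-order version of the dimension argument in \cite[Lemma 4.4]{St2}. In section 5 we find its exact decay rate outside an exponentially small set of cylinders. This replaces regular distortion, and section 6 derives Theorem 1.1 from it. Sections 7 and 8 prove the other two theorems.

\section{Preliminaries}

We use the standard theory of hyperbolic sets and Gibbs measures \cite{B1,KH,PP}. The letters $C,c$ denote positive constants, and $\lambda<1$ is a constant close enough to $1$.

\medskip\noindent{\bf Models.}
Put $d=\dim M-1=d_s+d_u$ and write points of $\R^d$ as $(s,u)\in\R^{d_s}\times\R^{d_u}$. A {\it model} of $\mt$ is a finite strongly connected directed graph with the following data. Each vertex carries a small transversal through a point of $\mt$, rescaled to a large ball in $\R^d$, with axes along $E^s$ and $E^u$ and with adapted norms. Each edge $e$ carries a Poincar\'e map $F_e$ and a transit time $\tau_e$. Using cut-offs, we extend $\tau_e$ to $\R^d$ and extend $F_e$ to a diffeomorphism of $\R^d$ that is linear outside a compact set. We may take $F_e$ as $C^1$-close as we like to the product of a linear contraction and a linear expansion.

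We use two models. The {\it Markov model} comes from a Markov family with aperiodic matrix, by passing to long blocks. In the {\it full model} the vertices form a $\rho_0$-dense subset of $\mt$, with $\rho_0$ very small, and there is an edge from $z$ to $z'$ when $d(\phi_1z,z')\le C\rho_0$. This graph is strongly connected because $\phi_1$ is chain transitive on $\mt$.

Finite paths are called {\it words}, and closed ones {\it loops}. Let $\Sigma$ be the space of bi-infinite paths, with shift $\sigma$. We write its points as $z=(y,x)$, with {\it past} $y$ and {\it future} $x\in\Sigma^+$. All concatenations are assumed admissible, and $[w]$ is the set of futures beginning with $w$. Each $z$ has a unique bounded orbit. Its initial point $\pi(z)$ is close to $0$ and represents a point of $\mt$. It is the intersection of a stable leaf $X_x$, a graph $u=X_x(s)$, with an unstable leaf $Y_y$, a graph $s=Y_y(u)$. Both graphs have small slope.

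The strong stable and unstable manifolds lie over these leaves as graphs of time functions $T_x$ on $X_x$ and $S_y$ on $Y_y$. These are defined up to constants, which we fix at reference points, and
\begin{equation}\label{TS}
T_{ex}=\tau_e+T_x\circ F_e+\con,\qquad S_{ye}\circ F_e=S_y-\tau_e+\con .
\end{equation}
On compact sets, $X_x$ and $T_x$ are bounded in every $C^k$. They change by at most $C_k\lambda^n$ in $C^k$ when $x$ is changed after its first $n$ symbols. The same holds for $Y_y$ and $S_y$.

\medskip\noindent{\bf Temporal distances.}
Set $H(y,x)=(T_x-S_y)(\pi(y,x))$ and
$$\Delta(y,y';x,x')=H(y,x)-H(y,x')-H(y',x)+H(y',x').$$
Up to sign, this is the temporal distance of the corresponding rectangle. By (\ref{TS}), $\Delta(y,y';wx,wx')=\Delta(yw,y'w;x,x')$. Let $\osc(w)$ be the supremum of the modulus of this number over $y,y',x,x'$. Then
\begin{equation}\label{mono}
\osc(vwv')\le\osc(w)\le C\lambda^{|w|}.
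\end{equation}
Halfway along $w$ the rectangle has size $O(\lambda^{|w|/2})$. So for a flat flow $\osc(w)=O(e^{-a|w|})$ for every $a$.

Conversely, in the full model every rectangle of small size $\rho$ arises in this way from a word of length at least $c|\log\rho|$. Indeed, its corners can be coded by the same vertices for as long as they stay $\rho_0$-close.

\medskip\noindent{\bf Ruelle operators.}
Consider the Markov model, and fix a past $y^*$ at each vertex. Sinai's construction gives a H\"older function
$$r(ex)=H(y^*e,x)-H(y^*,x)+\con(e)$$
on $\Sigma^+$ which is cohomologous to the roof function. Its Birkhoff sums satisfy
\begin{equation}\label{roof}
r_n(vx)-r_n(vx')=\Delta(y^*v,y^*;x,x'),\qquad |v|=n .
\end{equation}
The equilibrium state of a H\"older potential on $\mt$ is the suspension of a Gibbs measure $\mu$. Let $g$ be the normalized potential of $\mu$ on $\Sigma^+$, and put
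$$\LL_sh(x)=\sum_e e^{g(ex)-sr(ex)}h(ex),\qquad \LL=\LL_0,\qquad \LL1=1 .$$
Fix $\theta<1$ such that $g$ and $r$ are Lipschitz in the metric $\theta^{|x\wedge x'|}$, where $x\wedge x'$ is the common initial word. Let $\|h\|_b=|h|_\infty+|h|_\theta/|b|$, with $|h|_\theta$ the Lipschitz constant. The operators are {\it eventually contracting} if for every $\ep>0$ there are $C,a_0,b_0>0$ and $\rho<1$ with
\begin{equation}\label{ec}
\|\LL_{a+ib}^n\|_b\le C|b|^\ep\rho^n,\qquad |a|\le a_0,\quad |b|\ge b_0,\quad n\ge1 .
\end{equation}

A family of words is {\it rare} if the cylinders of its words of length $n$ have total measure $O(e^{-cn})$. Birkhoff sums of continuous functions have exponential large deviations for $\mu$. Cutting orbits into long blocks gives the {\it upper deviation bound}: if $f_n$ is a subadditive sequence of continuous functions and $f_n/n\to f$ a.e., then $\mu\{f_n>(f+\ep)n\}=O(e^{-cn})$.

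\section{Linearization of the temporal distance}

In this section the model is arbitrary. Let $A_e:\R^d\to GL_D(\R)$ be smooth, and let $\chi_0\in C_c^\infty$ equal $1$ near $\pi(\Sigma)$. On $\C^D$-valued currents of degree $d_s$ define
$$L_e\omega=\pm(F_e)_*(\chi_0A_e\omega),$$
where the sign records whether $F_e$ preserves the orientation of stable leaves.

We use anisotropic Sobolev spaces as in \cite{FRS}. Let $\beta$ be a smooth non-decreasing function of $|\xi_u|/|\xi_s|$, equal to $0$ below $1/2$ and to $1$ above $2$. Let $a(\xi)>0$ be smooth and equal to $|\xi_u|^\beta|\xi_s|^{\beta-1}$ for large $\xi$. Let $\hh=\hh_R$ be the direct sum, over the vertices, of copies of $\{\omega:a^R\widehat\omega\in L^2\}$. The operator $L_e$ maps the summand of the source of $e$ to that of its target, and is zero on the others. For $w=e_1\ldots e_n$ put $L_w=L_{e_n}\cdots L_{e_1}$.

For vector functions $f,h\in C_c^\infty$, let $f[Y_y]$ be the integration current of $Y_y$ multiplied by $f$, and let $\eta_{x,h}(\omega)=\int_{X_x}h\cdot\omega$. Then
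\begin{equation}\label{pair}
\eta_{x,h}(f[Y_y])=(h\cdot f)(\pi(y,x)),\qquad L_e(f[Y_y])=(\chi_0A_ef)\circ F_e^{-1}\,[Y_{ye}],
\end{equation}
and $\eta_{x,h}L_e=\eta_{ex,h'}$ with $h'=\chi_0A_e^{T}(h\circ F_e)$.

\stm{Lemma 3.1}{The operator $L_e$ is bounded on $\hh_R$, with essential norm less than $\delta=C_0\lambda^R$, where $C_0$ does not depend on $R$. For $R>d$ we have $f[Y_y]\in\hh$, and $x\mapsto\eta_{x,h}\in\hh^*$ is norm continuous.}

\pf{Proof} Let $\xi'=(dF_e)^{-T}\xi$ and $\beta'=\beta(\xi')$. If $\beta'>0$ then $|\xi_u'|\le\lambda|\xi_u|$, and if $\beta<1$ then $|\xi_s|\le\lambda|\xi_s'|$. Hence $\beta'\le\beta$, and for large $\xi$
$$\log\frac{a(\xi')}{a(\xi)}=\beta'\log\frac{|\xi_u'|}{|\xi_u|}+(1-\beta)\log\frac{|\xi_s|}{|\xi'_s|}-(\beta-\beta')\log(|\xi_u||\xi_s'|)\le\log\lambda .$$
By the calculus of variable order \cite[Appendix]{FRS}, $a(D)^RL_ea(D)^{-R}$ is $(F_e)_*$ composed with a pseudodifferential operator of order zero. Its principal symbol is compactly supported in space and is at most $C\lambda^R$ for large $\xi$. This bounds the essential norm.

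The Fourier transform of $f[Y_y]$ is bounded, and decays rapidly outside the cone $\beta=0$. That of $\eta_{x,h}$ is bounded, and decays rapidly outside the cone $\beta=1$, uniformly in $x$. The remaining claims follow, the last by dominated convergence.\endofproof

We shall use the following remark repeatedly. Suppose that an operator $L$ on a Hilbert space has essential norm less than $\delta$, and that a family of functionals separates points. Then there are finitely many members $\eta_i$ of the family with
\begin{equation}\label{ehr}
\|L\omega\|\le\delta\|\omega\|+C\max_i|\eta_i(\omega)| .
\end{equation}
To see this, approximate $L$ by an operator of finite rank, and its functionals by linear combinations from the family. Note also that essential norms do not increase on passing to invariant subspaces or quotients.

\medskip
Until the Appendix we take $A_e=\begin{pmatrix}1&0\\-\tau_e&1\end{pmatrix}$. Let $\omega_y=\chi_0(1,S_y)[Y_y]$, and let $\eta_x=\eta_{x,h}$ with $h=\chi_0(T_x,-1)$. By (\ref{TS}) and (\ref{pair}), $\eta_xL_w\omega_y=H(yw,x)+\con(y,w)$. Therefore
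\begin{equation}\label{coef}
(\eta_x-\eta_{x'})L_w(\omega_y-\omega_{y'})=\Delta(yw,y'w;x,x').
\end{equation}
Let $V$ be the closed span of the vectors $L_v(\omega_y-\omega_{y'})$. Let $V_0\subset V$ be the common kernel of the functionals $(\eta_x-\eta_{x'})L_v$. In both families $v$ may be empty. Write $Q_w$ for the operator induced by $L_w$ on $\qq=V/V_0$.

\stm{Lemma 3.2}{Let $\delta<\lambda$, and put $\osc(\emptyset)=1$. Then
\begin{equation}\label{comp}
c\,\osc(w)\le\|Q_w\|\le C\sum_{w=vw'v'}\delta^{|v|+|v'|}\osc(w')\le C'\lambda^{|w|}.
\end{equation}
If $|v|=|v'|=\ell$, then, with $C$ independent of $\ell$,
\begin{equation}\label{honest}
\|Q_{vwv'}\|\le C\delta^\ell\|Q_w\|+C_\ell\osc(w).
\end{equation}}

\pf{Proof} The first inequality follows from (\ref{coef}). The functionals above separate the points of $\qq$, and the vectors above separate those of $\qq^*$. By (\ref{mono}), each corresponding coefficient of $Q_{w'}$ is at most $C\osc(w')$. Apply (\ref{ehr}) to the operators $Q_e$ to remove letters from the right end of $w$. Then apply it to the $Q_e^*$ to remove letters from the left end. This gives the second inequality, and (\ref{mono}) gives the third.

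For (\ref{honest}), approximate $Q_v$ and $Q_{v'}$ within $\delta^\ell$ by finite rank operators built from the same vectors and functionals. Since $\|Q_v\|,\|Q_{v'}\|\le C$, the total error is at most $C\delta^\ell\|Q_w\|$.\endofproof

For an operator $B$ attached to a word of length $n$, and $t<|\log\delta|$, put
$$\Phi_t(B)=\sum_i\log_+(e^{tn}|\zeta_i|),\qquad \Psi_t(B)=\sum_i\log_+(e^{tn}s_i(B)).$$
Here $\zeta_i$ are the eigenvalues of $B$, with multiplicity, and $s_1\ge s_2\ge\ldots$ are its approximation numbers. Weyl's inequality gives $\Phi_t\le\Psi_t$. Also $\Psi_t(B)=\max_{k\ge0}\log(e^{tnk}\|\wedge^kB\|)$, so $\Psi_t$ is subadditive under concatenation.

\stm{Lemma 3.3}{Given $t_0$, let $R$ be large. For $t\le t_0$ there is a continuous function $\Phi^0_t$ such that for every loop $w$
$$\Phi_t(L_w)=|w|\,\Phi_t^0(\lambda_1(w),\ldots,\lambda_d(w)),$$
where $\lambda_i(w)$ are the Lyapunov exponents, per symbol, of the periodic orbit of $w$.}

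\pf{Proof} This is the usual computation of resonances at a hyperbolic fixed point. Let $n=|w|$. Let $F$ be the composition of the maps along $w$, with fixed point $p$, and choose coordinates in which the unstable leaf of $p$ is $\{s=0\}$. Fix $j_0$ with $C\lambda^{j_0}<e^{-t_0}$.

For $l\ge j_0$, consider the currents $\sum_{|\alpha|\le j_0}f_\alpha(u)\partial^\alpha\delta_0(s)$ with $f_\alpha\in C^{l+|\alpha|}$ supported in a fixed compact set. On this space $L_w$ is triangular with respect to $|\alpha|$. Its $j$-th diagonal block is composition with the contraction $F^{-1}|_{s=0}$, times a weight of size at most $(C\lambda^j)^n$. On functions with zero $(l-1)$-jet at $p$, this block has spectral radius at most $(C\lambda^l)^n$.

So the spectrum outside the disc of radius $e^{-t_0n}$ is that of the action on Taylor jets at $p$. It does not depend on $l$. Hence the generalized eigenvectors have smooth coefficients, and they lie in $\hh$ for large $R$. Since the $A_e$ are lower unitriangular, these eigenvalues are, up to sign, a fixed list of monomials in the eigenvalues of $dF(p)$ and their inverses.

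Conversely, let $\omega\in\hh$ be a generalized eigenvector with eigenvalue outside this disc. It lies in the range of every power of $L_w$, so it has compact support in $\{s=0\}$. Thus it is a finite sum $\sum f_\alpha(u)\partial^\alpha\delta_0(s)$. Up to a constant factor, $\widehat f_\alpha$ is the Fourier transform of $s^\alpha\omega\in\hh$ restricted to $\xi_s=0$. So $\widehat f_\alpha=O(|\xi_u|^{-R})$ and $f_\alpha\in C^{R-d-1}$. The coefficients of top order $j$ form a continuous generalized eigenvector of the $j$-th block, which forces $j\le j_0$. So $\omega$ belongs to the space above.\endofproof

\section{A lower bound on all cylinders}

\stm{Proposition 4.1}{Assume {\rm (NF)}. In both models there is $K>0$ such that $\osc(w)\ge ce^{-K|w|}$ for every word $w$.}

Fix a loop $q$ and an integer $j$. Let $y_0$ and $x_0$ be the periodic past and future of $q$. For a past $y$, let $Z_y$ be the space of $j$-jets, at points of $Y_y$, of pairs consisting of a transversal to $Y_y$ and a function on it modulo constants. The coordinates $(s-Y_y(u),u)$ identify all $Z_y$ with one Euclidean space. Let $J_y(x)\in Z_y$ be the jet of $(X_x,T_x)$.

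By (\ref{TS}), each edge induces a diffeomorphism $Z_y\to Z_{ye}$ taking $J_y(ex)$ to $J_{ye}(x)$. Let $\varphi_y:Z_{yq}\to Z_y$ be the inverse of the map induced by $q$. The map $\varphi=\varphi_{y_0}$ fixes $J_{y_0}(x_0)$. Its derivative there is triangular, and the eigenvalues are non-empty products of stable multipliers and inverse unstable multipliers of $q$. So $\varphi$ is a contraction near this point.

We use non-stationary normal forms (\cite{GK}; see \cite[Theorem 4.3 and Corollary 4.4]{K}) in the following form. {\it Consider all bi-infinite sequences taken from a $C^\infty$-compact set of germs fixing $0$, whose derivatives at $0$ are close enough to a given linear contraction. There are $C^\infty$ coordinate changes, depending continuously on the sequence, in which all compositions of consecutive germs, and their inverses, are polynomials of degree at most a constant $d_0$.}

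This applies to the maps $\varphi_y$, centred at $J_y(x_0)$, for all $y$ ending in a fixed high power of $q$. The constant sequence gives coordinates on the basin of $\varphi$ in which $\varphi$ is a polynomial automorphism with fixed point $0$. In these coordinates put $J=J_{y_0}$, let $\Omega$ be the range of $J$, and let $\Omega_w=J([w])$.

\stm{Lemma 4.2}{For each degree there are $C,c$ and finitely many words with the following property. For every real polynomial $P$ of at most that degree, one of these words $v$ satisfies, for all $w$,
$${\rm diam}\,P(\Omega_{vw})\ge ce^{-C|w|}\,{\rm diam}\,P(\Omega).$$}

We first derive the proposition from this lemma.

\medskip
\pf{Proof of Proposition 4.1} Start with the full model. By (NF) there are $K_0$ and arbitrarily long words with $\osc(w)\ge e^{-K_0|w|}$. Take $R$ so large that $\delta<e^{-7K_0}$. By (\ref{comp}), the joint spectral radius of the $Q_e$ is at least $e^{-K_0}$.

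The generalized Berger--Wang formula of Shulman and Turovski\u{\i} (see \cite[Theorem 1.3]{M}) says that the joint spectral radius of finitely many operators is the larger of their joint essential spectral radius and $\limsup_n\max_{|w|=n}\rho(Q_w)^{1/n}$. So some word $q$ has spectral radius $\rho(Q_q)\ge e^{-2K_0|q|}$. It is a loop, since otherwise $Q_q^2=0$. Now (\ref{comp}) gives
$$e^{-6K_0n|q|}\le\|Q_{q^{3n}}\|\le C\osc(q^n)+Cn^2\delta^{n|q|}.$$
Hence there is $K_1$ with $\osc(q^{2n})\ge e^{-K_1n}$ for all large $n$. Choose $j$ with $\lambda^j<e^{-2K_1}$.

Let $J'$ and $\varphi'$ be the analogues of $J$ and $\varphi$ for unstable leaves along $X_{x_0}$. The point $\pi(yq^n,q^nx)$ is within $C\lambda^n$ of both $\pi(y_0,q^nx)$ and $\pi(yq^n,x_0)$. Replace the two leaves and their time functions by their Taylor polynomials at the latter points. Up to terms depending only on $x$ or only on $y$, this gives
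\begin{equation}\label{jet}
H(yq^n,q^nx)=\widehat H(\varphi^nJ(x),\varphi'^nJ'(y))+O(\lambda^{jn}),
\end{equation}
where $\widehat H$ is a fixed smooth function. (Polynomial approximation of $\Delta$ is also central in \cite{TZ}.) Expanding $\widehat H$ to order $j$ in its first variable, we get
$$\Delta(yq^{2n},y'q^{2n};x,x')=P(J(x))-P(J(x'))+O(\lambda^{jn}),$$
where $P$ depends on $n,y,y'$ and has degree at most $jd_0$. For suitable $y,y'$ we have ${\rm diam}\,P(\Omega)\ge e^{-K_1n}/2$.

Join the word $v$ of Lemma 4.2 to a given word $w$ by a path of bounded length. By (\ref{mono}),
$$\osc(w)\ge ce^{-C|w|-K_1n}-C\lambda^{jn}.$$
Taking $n$ to be a large multiple of $|w|$ proves the claim for the full model.

It follows that every ball of small radius $\rho$ in $\mt$ contains a rectangle with $|\Delta|\ge\rho^C$. A Markov cylinder of length $n$, thickened along the flow, contains a ball of $\mt$ of radius $ce^{-Cn}$. This is because the elements of a Markov family have non-empty interior and the holonomies are H\"older. The claim for the Markov model follows.\endofproof

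Let $m$ be the dimension of the real Zariski closure ${\cal S}$ of $\Omega$. If $m=0$, then $\Omega$ is finite and $\varphi(\Omega)\subset\Omega$, so $\Omega=\{0\}$ and Lemma 4.2 is trivial. Assume $m\ge1$.

\stm{Sublemma 4.3}{Let $\Gamma$ range over a $C^\infty$-bounded family of graphs over $(m-1)$-dimensional discs. There are $C,c$ such that no $\Omega_w$ lies in the $ce^{-C|w|}$-neighbourhood of any $\Gamma$.}

\pf{Proof} After extending $w$ by a bounded number of letters, we may assume that it is long and ends in a high power of $q$. Consider the map $Z_{y_0}\to Z_{y_0wq^n}$ induced by $wq^n$, followed by normal coordinates for the sequence $\varphi_{y_0wq^{n-1}},\ldots,\varphi_{y_0w}$, continued by $\varphi$ on both sides. It has the form $\Pi\circ G$, with the following bounds. The map $\Pi$ is a polynomial of degree at most $d_0$, with coefficients $O(e^{C_1n})$. The map $G$ has $C^l$-norm at most $e^{C(l)|w|}$ on the $e^{-C|w|}$-neighbourhood of $J(wx_0)$.

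Fix $l$ with $e^{C_1}\lambda^l<e^{-1}$. Polynomials of degree at most $k$ span a space of dimension at least $\binom{k+m}{m}$ on $\Omega$. The same is true on each $\varphi^i(\Omega)$. Fix $k$ with
$$p:=\binom{k+m}{m}>(kld_0+1)^{m-1}.$$
Choose $x_1,\ldots,x_p$ close to $x_0$ such that these polynomials interpolate arbitrary values at the points $J(x_i)$. This property persists under small displacements of the points.

Suppose that $\Omega_w$ is within $\ep$ of $\Gamma$. Take $n=C_2|w|$ with $C_2$ large, and assume $\ep\le\lambda^{ln}$. The points $J(wq^nx_i)$ lie within $C\lambda^n$ of $J(wx_0)$. Replace $G|_\Gamma$ by its Taylor polynomial of degree $l$ at a nearby point. We find that the points $\Pi G(J(wq^nx_i))$ lie within
$$Ce^{C_1n+C(l)|w|}\lambda^{ln}\le Ce^{-n/2}$$
of the image of a polynomial map of degree at most $ld_0$ defined on $\R^{m-1}$. By continuity of the normal coordinates, these points tend to $J(x_i)$ as $n\to\infty$, uniformly in $w$.

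So for long $w$, that image contains $p$ points at which polynomials of degree at most $k$ interpolate arbitrary values. But on the image they span a space of dimension at most $(kld_0+1)^{m-1}<p$. Hence $\ep>\lambda^{lC_2|w|}$.\endofproof

\pf{Proof of Lemma 4.2} Let $P$ be non-constant on $\Omega$. Choose a cylinder on which $P\ne P(0)$. Among its subcylinders choose $[v]$ so that the Zariski closure ${\cal S}_v$ of $\Omega_v$ is minimal. All smaller cylinders have the same closure, and therefore ${\cal S}_v$ is irreducible. Shrinking $[v]$, we may assume that $\Omega_v$ lies in a small patch of the non-singular part of ${\cal S}_v$.

By Sublemma 4.3, $\dim{\cal S}_v=m$, so ${\cal S}_v$ is a component of ${\cal S}$ of top dimension. Since $\varphi(\Omega)\subset\Omega$, the map $\varphi$ permutes these components. Thus ${\cal S}_v$ is invariant under a power of $\varphi$, and being closed it contains $0$. Hence $P$ is not constant on ${\cal S}_v$.

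Shrinking $[v]$ again, we may assume that the differential of $P|_{{\cal S}_v}$ does not vanish on the patch. For $P'$ near $P$, the level sets of $P'$ in the patch form a family as in Sublemma 4.3. The set $\Omega_{vw}$ is within $C\,{\rm diam}\,P'(\Omega_{vw})$ of one of them. This gives the inequality for all $P'$ near $P$. The lemma follows by compactness of the unit sphere in the space of polynomials modulo those constant on $\Omega$.\endofproof

\section{The decay rate on typical cylinders}

In this section and the next we assume (NF), use the Markov model and fix $\mu$. Take $R$ so large that $\delta<\min(\lambda,e^{-5K})$ and Lemma 3.3 holds with $t_0=3K$.

\stm{Proposition 5.1}{There are $m\ge1$, $\chi\in(0,K]$ and $t>\chi$ such that, for every $\ep>0$, all words outside a rare family satisfy
$$e^{-(\chi+\ep)|w|}\le s_m(Q_w)\le s_1(Q_w)\le e^{-(\chi-\ep)|w|},\qquad s_{m+1}(Q_w)\le e^{-t|w|}.$$}

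The operators $Q_e$ need not be injective, and the lower bound is the difficult part. The idea is that Lemma 3.3 prescribes the spectrum on $\hh$, while subadditivity prevents $V_0$ and $\hh/V$ from taking more than their typical share of it.

We need two lemmas. The first is the large deviation property studied by Gou\"ezel and Stoyanov \cite{GS}. Their criteria do not cover our situation, so we prove it in the Appendix. The second is a crude form of the avalanche principle \cite{GoS}.

\stm{Lemma 5.2}{Let $A_e:\R^d\to GL_D(\R)$ be smooth. Let $A^n(z)$ be their product along the first $n$ steps of the orbit of $\pi(z)$, and let $\gamma$ be the top Lyapunov exponent. Then for every $\ep>0$,
$$\mu\{z:|\log\|A^n(z)\|-\gamma n|>\ep n\}=O(e^{-cn}).$$}

\stm{Lemma 5.3}{Let $B_i$, $i\in{\mathbb Z}/p$, be operators on a Hilbert space with $\|B_i\|\le1$, $\|B_{i+1}B_i\|\ge\kappa>0$ and $s_2(B_i)\le(\kappa/10)^{3p}$. Then $\rho(B_p\cdots B_1)\ge(\kappa/4)^p$.}

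\pf{Proof} Approximate $B_i$ within $2(\kappa/10)^{3p}$ by an operator $B_i'$ of rank one and norm at most $1$. Then $\|B'_{i+1}B'_i\|\ge\kappa/2$, so $B'_p\cdots B'_1$ has an eigenvalue $\zeta$ with $|\zeta|\ge(\kappa/2)^p$. On the circle of radius $|\zeta|/2$ about $\zeta$, its resolvent has norm at most $6|\zeta|^{-2}$. The two products differ by less than $|\zeta|^2/6$. So $B_p\cdots B_1$ also has spectrum inside this circle.\endofproof

\pf{Proof of Proposition 5.1} {\it Step 1.} Let $\lambda_1\ge\ldots\ge\lambda_d$ be the exponents of $dF$ for $\mu$. We claim that for each $\ep$, the loops with $|\lambda_i(w)-\lambda_i|>\ep$ for some $i$ are rare.

Cut a loop of length $n$ into $p$ nearly equal arcs. Consider one arc, or two cyclically consecutive ones, and rotate the loop so that they are in the middle. Rotation changes the measure of the cylinder by a bounded factor. On the rotated cylinder, the product of $\wedge^kdF$ over these arcs varies by at most $C\lambda^{n/3}e^{Cn/p}$. This is negligible for a large fixed $p$. By Lemma 5.2, applied to each $\wedge^kdF$, outside a rare family all these products have their typical singular values up to factors $e^{\ep'n}$. Here $\ep'>0$ is arbitrary.

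It follows that $\sum_{i\le k}\lambda_i(w)\le\sum_{i\le k}\lambda_i+C\ep'$ for every $k$. If $\lambda_k>\lambda_{k+1}$ or $k=d$, Lemma 5.3 gives the reverse inequality up to $C\ep'$. The left side is concave in $k$, so the claim follows.

By Lemma 3.3, for $t\le3K$ there is a number $\phi(t)$ such that the loops with $|\Phi_t(L_w)-\phi(t)n|>\ep n$ are rare.

\medskip
{\it Step 2.} Let $Q'_w$ be the operator induced on $V_0\oplus\hh/V$. Eigenvalues outside the disc of radius $\delta^n$ are additive over subspaces and quotients, so
\begin{equation}\label{add}
\Phi_t(L_w)=\Phi_t(Q_w)+\Phi_t(Q_w').
\end{equation}
By Kingman's theorem, $\Psi_t(Q_w)/n$ and $\Psi_t(Q'_w)/n$ converge a.e. to finite limits $\psi(t)$ and $\psi'(t)$. This holds for $t$ up to $4K$. So $Q\oplus Q'$ has only finitely many Lyapunov exponents above $-t$ when $t\le3K$, say $\kappa_1,\ldots,\kappa_k$, and $\psi(t)+\psi'(t)=\sum(t+\kappa_i)$.

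If $k\ge1$, the top exponent of $\wedge^k(Q\oplus Q')$ is simple. Apply Lemma 5.3 to the two halves of a loop. For all loops outside a set whose measure tends to zero, we get
$$\Phi_t(Q_w\oplus Q'_w)\ge\log\big(e^{tnk}\rho(\wedge^k(Q_w\oplus Q'_w))\big)\ge(\psi(t)+\psi'(t)-\ep)n .$$
The total measure of the loops of length $n$ is bounded below. So Step 1 and (\ref{add}) give $\psi(t)+\psi'(t)\le\phi(t)$. This is trivial if $k=0$.

By the upper deviation bound, $\Phi_t(Q_w')\le\Psi_t(Q'_w)\le(\psi'(t)+\ep)n$ outside a rare family. Therefore (\ref{add}) gives
\begin{equation}\label{low}
\Psi_t(Q_w)\ge\Phi_t(Q_w)\ge(\psi(t)-2\ep)n
\end{equation}
for all loops outside a rare family. Any word can be closed by a path of fixed length. By subadditivity and the Gibbs property, the lower bound for $\Psi_t$ extends, with $3\ep$, to all words outside a rare family.

\medskip
{\it Step 3.} Let $-\chi$ be the top exponent of $Q$. By (\ref{comp}) and Proposition 4.1, $0<\chi\le K$. Let $m$ be its multiplicity. Choose $\chi<t<t'<3K$ so that there is no other exponent above $-t'$. Then $\psi(t)=m(t-\chi)$ and $\psi(t')=m(t'-\chi)$.

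Outside a rare family we have the lower bound (\ref{low}) for $\Psi_t$, together with $s_1(Q_w)\le e^{-(\chi-\ep)n}$ and $\Psi_{t'}(Q_w)\le(\psi(t')+\ep)n$. If $s_{m+1}(Q_w)>e^{-tn}$, then $\Psi_{t'}\ge\Psi_t+(m+1)(t'-t)n$, which is impossible for small $\ep$. So $\Psi_t(Q_w)$ has at most $m$ non-zero terms, each at most $(t-\chi+\ep)n$. The lower bound now forces $s_m(Q_w)\ge e^{-(\chi+C\ep)n}$.\endofproof

\section{Proof of Theorem 1.1}

In place of the diameter of a cylinder we use
$$N(w)=C\sup_{v,v'}\lambda^{-|v|-|v'|}\|Q_{vwv'}\| .$$
By (\ref{comp}), $N(w)$ is comparable to $\|Q_w\|$. For a suitable $C$,
\begin{equation}\label{N}
ce^{-K|w|}\le\osc(w)\le N(w),\qquad N(vwv')\le\lambda^{|v|+|v'|}N(w).
\end{equation}
Given $b$ and $\eta_0>0$, call $w$ {\it good} if $\eta_0\le|b|\osc(w)$ and $|b|N(w)\le1$.

\stm{Lemma 6.1}{There is $\eta_0>0$ such that the following holds for large $|b|$. For all $x$ outside a set of measure $O(|b|^{-c})$, the first $C\log|b|$ letters of $x$ contain good subwords with at least $c\log|b|$ different right endpoints.}

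We postpone the proof and first run a version of Dolgopyat's argument \cite{D}.

\medskip
\pf{Proof of Theorem 1.1} {\it Step 1: regularity.} Put $D(x,x')=|b|N(x\wedge x')$. By (\ref{N}) there is $\alpha\in(0,1]$ with $\theta^{|w|}\le CN(w)^\alpha$. Say that a function $G>0$ {\it controls $h$ with constant $E$} if $|h|^2\le G$ and
$$|h(x)-h(x')|\le E\,D(x,x')^\alpha\,G(x)^{1/2}\qquad\mbox{whenever }D(x,x')\le1 .$$
For such a pair, $D(ex,ex')\le\lambda D(x,x')$. Also $|b||r(ex)-r(ex')|\le D(x,x')$ by (\ref{roof}), and $|g(ex)-g(ex')|\le C|b|^{-\alpha}D(x,x')^\alpha$.

Fix $\lambda_*\in(\lambda^\alpha,1)$. For large $|b|$, these bounds and the Cauchy--Schwarz inequality show that $\LL G$ controls $\LL_{ib}h$ with constant $2+\lambda_*E$. Fix $E>2/(1-\lambda_*)$.

If $\|h\|_b\le1$, then $1$ controls $h$ with constant $C|b|$. So after $C\log|b|$ applications of $\LL_{ib}$ we reach a function $h_0$ which $1$ controls with constant $E$. Put $h_k=\LL_{ib}^kh_0$.

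\medskip
{\it Step 2: cancellation.} Let $n_0$ be large and let $w$ be good. Take $y,y'$ and two futures in $[w]$ that realize $\osc(w)$. Let $v,v'$ be the last $n_0$ letters of $y,y'$, and let $wv_1,wv_2$ be the initial words of the two futures with $|v_i|=n_0$. By (\ref{N}), changing the remaining letters changes $b\Delta$ by at most $4\lambda^{n_0}$. Hence
\begin{equation}\label{uni}
\eta_0/2\le|b\,\Delta(y^*v,y^*v';x_1,x_2)|\le1\qquad\mbox{for all }x_i\in[wv_i].
\end{equation}
We claim that there is $\eta>0$ with the following property. If $G$ controls $h$ with constant $E$, then
\begin{equation}\label{gain}
|\LL_{ib}^{n_0}h|^2\le(1-\eta)\LL^{n_0}G\quad\mbox{on all of }[wv_1]\mbox{ or on all of }[wv_2].
\end{equation}
For words $a$ of length $n_0$, put $p_a=e^{g_{n_0}(ax)}$ and $z_a(x)=e^{-ibr_{n_0}(ax)}h(ax)$. Let $\bar z=\sum p_az_a=\LL_{ib}^{n_0}h(x)$. Then
$$\LL^{n_0}G(x)-|\bar z|^2=\sum_ap_a\big(G(ax)-|z_a|^2\big)+\sum_ap_a|z_a-\bar z|^2 .$$
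Suppose that the inequality in (\ref{gain}) fails at some $x_1\in[wv_1]$ and some $x_2\in[wv_2]$. At both points we then have $z_a/\bar z=1+O_{n_0}(\sqrt\eta)$ and $G(ax)\le4|z_a|^2$ for all $a$. The second bound gives $|h(ax_2)/h(ax_1)-1|\le2E\lambda^{\alpha n_0}$. By (\ref{roof}),
$$1+O_{n_0}(\sqrt\eta)=\frac{z_v(x_1)z_{v'}(x_2)}{z_v(x_2)z_{v'}(x_1)}=e^{-ib\Delta(y^*v,y^*v';x_1,x_2)}\big(1+O(E\lambda^{\alpha n_0})\big).$$
This contradicts (\ref{uni}) if we take first $n_0$ large and then $\eta$ small.

\medskip
{\it Step 3: iteration.} Choose $\eta'>0$ with $(1-\eta')^{n_0}\ge1-\eta$ and $2+\lambda_*E\le E\sqrt{1-\eta'}$. Define
$$G_0=1,\qquad G_k=(1-\eta'1_{W_k})\LL G_{k-1}.$$
Here $W_k$ is empty for $k<n_0$. For $k\ge n_0$ it is the union, over all good $w$, of the cylinders that (\ref{gain}) selects for the pair $h_{k-n_0}$, $G_{k-n_0}$.

By induction, $G_k$ controls $h_k$ with constant $E$. Indeed, Step 1 gives the bound on differences, and gives $|h_k|^2\le G_k$ off $W_k$. On $W_k$ use (\ref{gain}) and $G_k\ge(1-\eta')^{n_0}\LL^{n_0}G_{k-n_0}$. Therefore
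$$\int|h_n|^2d\mu\le\int\prod_{k=1}^n\big(1-\eta'1_{W_k}(\sigma^kx)\big)\,d\mu(x).$$
Take $n$ of order $\log|b|$, large enough for Lemma 6.1 applied to $\sigma^{n_0}x$. Read $x$ from left to right. Make a trial whenever a good word starting at a position $k\in[n_0,n]$ has just been completed, provided that at least $n_0$ letters have passed since the previous trial. With conditional probability at least a constant $p_0>0$, the next $n_0$ letters put $\sigma^kx$ in $W_k$.

Different trials have different $k$, by (\ref{N}) and $\lambda^{n_0}<\eta_0$. By Lemma 6.1, the integral is at most $C|b|^{-c}+(1-p_0\eta')^{c\log|b|}=O(|b|^{-c'})$.

\medskip
{\it Step 4: conclusion.} The Lasota--Yorke inequality reads $|\LL_{ib}^kh|_\theta\le C(|b||h|_\infty+\theta^k|h|_\theta)$. With the spectral gap of $\LL$ it gives
$$|h_{n+k}|\le\LL^k|h_n|\le\int|h_n|\,d\mu+C|b|e^{-ck}.$$
Using the Lasota--Yorke inequality again, we get $\|\LL_{ib}^n\|_b\le|b|^{-c}$ for all $n\ge C_1\log|b|$.

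Fix $n=\lceil2C_1\log|b|\rceil$. The subharmonic function $s\mapsto\log\|\LL_s^n\|_b$ is at most $C\log|b|$ on the disc $|s-ib|\le1$, and at most $-c\log|b|$ on its vertical diameter. By the two-constants theorem, $\|\LL^n_{a+ib}\|_b\le|b|^{-c/2}$ for $|a|\le a_0$. Also $\|\LL_{a+ib}^k\|_b\le Ce^{C|a|k}$ for all $k$. Dividing an arbitrary exponent by $n$ and decreasing $a_0$ gives (\ref{ec}). This proves (a).

If $\LL_{ib}$ had spectral radius one for some $b\ne0$, the same would hold for all integer multiples of $b$ \cite{PP}, contradicting (a). So the flow is weak mixing. For a weak mixing flow, (\ref{ec}) implies exponential mixing of the corresponding equilibrium state \cite{D}, and (\ref{ec}) for the zero potential implies (c) \cite{PS}. See \cite{St1} for these implications on basic sets.\endofproof

\pf{Proof of Lemma 6.1} Let $n=\lfloor\chi^{-1}\log|b|\rfloor$. We choose, in this order, small $\ep_0$ and $\ep_1$, a large $\ell$, and $\ep\ll\ep_0\ep_1$. Put $p=\lfloor\ep_0n/\ell\rfloor$. Split an initial word of $x$ into $p$ blocks of length $\ell$, a central word of length $n-p\ell$, and $p$ further blocks of length $\ell$. Let $w_{ij}$ be the central word together with its $i$ nearest left blocks and $j$ nearest right blocks.

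Let $\alpha_j=-\log\|Q_v\|\ge0$, where $v$ is the $j$-th right block. After discarding a set of measure $O(e^{-cn})$, we may assume that all $w_{ij}$ satisfy Proposition 5.1. We may also assume that $\alpha_j\ge(\chi-\ep_1)\ell$ for all but $\ep_1p$ values of $j$, and likewise on the left.

Write $\wedge^mQ_{w_{ij}}=B_j(\wedge^mQ_{w_{00}})B_i'$, where $\|B_j\|,\|B'_i\|\le1$. After normalization, the middle factor is within $e^{-(t-\chi)n/2}$ of a rank one operator $f\otimes f'$, with $f,f'$ unit vectors. For small $\ep_0$ this error is negligible compared with
$$\|\wedge^mQ_{w_{ij}}\|/\|\wedge^mQ_{w_{00}}\|\ge e^{-2m(\chi\ep_0+2\ep)n}.$$
So this ratio equals $(1+o(1))\|B_jf\|\,\|B_i'^*f'\|$. Put $\beta_j=\log(\|B_{j-1}f\|/\|B_jf\|)$. Then $\beta_j\ge m\alpha_j$ and $\sum\beta_j\le m\chi p\ell+C\ep n$.

For any operators, $\|\wedge^m(AB)\|\le\|AB\|\,\|A\|^{m-1}\|\wedge^mB\|/\|B\|$. Hence, with $\gamma_j=\beta_j-(m-1)\alpha_j$,
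\begin{equation}\label{step}
\|Q_{w_{ij}}\|\ge e^{-\gamma_j-1}\|Q_{w_{i,j-1}}\|\qquad\mbox{for every }i .
\end{equation}
The numbers $\gamma_j-\min(\alpha_j,\chi\ell)$ are non-negative, and their sum is at most $C\ep_1p\ell$. Call $j$ {\it bad} if $\gamma_j>2\chi\ell$. Then
\begin{equation}\label{bad}
\sum_{j\ {\rm bad}}\gamma_j\le C\ep_1p\ell .
\end{equation}
In the same way we get numbers $\gamma_i'$ for the left blocks, satisfying the analogues of (\ref{step}) and (\ref{bad}).

For $p/4\le j\le3p/4$, let $i(j)$ be the least $i$ with $|b|N(w_{ij})\le1$. By Proposition 5.1, $1\le i(j)<p$. If $i(j)=i$, then $ce^{-\gamma_i'}\le|b|N(w_{ij})\le1$. By (\ref{N}), this can happen for at most $C(1+\gamma_i'/\ell)$ values of $j$. So (\ref{bad}) and its analogue show that, for all but $C\ep_1p$ values of $j$, none of $j+1$, $i(j)$, $i(j)+1$ is bad on its side. These constants $C$ do not depend on $\ep_1$ or $\ell$.

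For such $j$ and $i=i(j)$, we have $|b|N(w_{ij})\ge ce^{-2\chi\ell}$ and
$$\|Q_{w_{i+1,j+1}}\|\ge e^{-4\chi\ell-2}\|Q_{w_{ij}}\| .$$
Since $\delta<e^{-5\chi}$ and $\ell$ is large, (\ref{honest}) gives $\osc(w_{ij})\ge c_\ell\|Q_{w_{ij}}\|$. So $w_{ij}$ is good, with $\eta_0$ depending only on $\ell$. For small $\ep_1$ there are at least $p/4$ such $j$.\endofproof

\section{Proof of Theorem 1.2}

Suppose first that the flow is jointly integrable. By (\ref{roof}), $r$ is locally constant. Let it take $p$ values. Write the roof function as $r+f\circ\sigma-f$. In a flow box over a long cylinder, the function $h(z,t)=t+f(z)$ is constant on local strong stable and unstable sets. So it defines a H\"older function on an open subset of $\mt$. Let $\chi_1\ge0$ be a non-zero Lipschitz function supported there, and put $A=\chi_1e^{ibh}$.

By Dirichlet's theorem there are arbitrarily large $b$ with $|e^{ibr}-1|\le Cb^{-1/p}$. For these $b$ and $t\ge1$,
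$$\int\bar A\cdot A\circ\phi_t\,d\nu=e^{ibt}\int\chi_1\cdot\chi_1\circ\phi_t\,d\nu+O(tb^{-1/p}).$$
Take $t$ near $\log^2b$ with $e^{ibt}=-1$. Exponential mixing would give $|\int A\,d\nu|^2=-(\int\chi_1d\nu)^2+o(1)$, which is absurd.

By Theorem 1.1, it remains to prove the following.

\stm{Proposition 7.1}{A flat analytic flow satisfying {\rm (Z)} is jointly integrable.}

We construct a formal function whose restrictions to the leaves are the time functions, and then prove that it converges. The second step uses the Lelong number technique of Bombieri \cite{Bo}. For Anosov systems, analytic regularity of solutions of cohomological equations is due to de la Llave \cite{Ll}.

Use the full model with analytic transversals. The functions $Y_y$ and $S_y$ extend holomorphically, with uniform bounds, to a neighbourhood of the closed unit ball of $\C^{d_u}$. Let $B$ be the open ball. Along the leaves, each $F_e^{-1}$ maps $B$ into a compact subset of a smaller ball $B'$. Near $Y_y$ we use the coordinates $(s-Y_y(u),u)$, again written $(s,u)$, so that $\pi(y,x)=(0,a_x)$. Every statement below has a {\it twin}, with stable and unstable exchanged.

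Fix a loop $q$, with periodic past $y_0$ and future $x_0$. Pasts $y_0w$ and futures $wx_0$ are called {\it special}. Let $f$ be a formal series and let $p_n$ converge exponentially to its base point. Write $f(p_n)\sim0$ if, for every $a$, all sufficiently high truncations of $f$ are $O(e^{-an})$ at $p_n$.

\stm{Lemma 7.2}{{\rm (a)} For every $\ep>0$ there are $C$ and a finite set $\Xi$ of special futures such that, for all $y$, all $k\ge1$ and all $f$ holomorphic on $B$,
$$\sup_{B'}|f|\le\ep^k\sup_B|f|+C^k\max_{x\in\Xi,\ |\beta|\le k/2}|\partial^\beta f(a_x)|/\beta!\,.$$

{\rm (b)} Let $f$ be a formal series on $Y_y$ at $\pi(y,wx_0)$. If $f(\pi(y,wq^nx))\sim0$ for every $x$, then $f=0$.}

\pf{Proof} (a) Otherwise, take counterexamples $y_n,k_n,f_n$ with $\sup_B|f_n|=1$, with $C=n$, and with $\Xi$ consisting of the first $n$ special futures. We may assume $y_n\to y$. The functions $k_n^{-1}\log|f_n|$ are non-positive and plurisubharmonic, and their suprema on $B'$ are at least $\log\ep$. So a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\psi\not\equiv-\infty$.

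By Taylor's formula, $\psi(u)\le\frac12\log|u-a_x|+C$ near $a_x$, for every special $x$. By Siu's theorem \cite{Si}, the points where the Lelong number of $\psi$ is at least $1/2$ form a proper analytic subset of $B$. Special futures are dense, so this contradicts (Z).

(b) Suppose that the $l$-jet of $f$ is non-zero. Transport a high truncation of $f$ along the first $n$ letters of $wx_0$, and call the result $f_n$. The action on $l$-jets is invertible, so Cauchy's estimate gives $\sup_B|f_n|\ge ce^{-Cln}$. On the other hand, (a) with $k=1$ gives
$$\sup_B|f_{n+1}|\le\ep\sup_B|f_n|+O(e^{-an}).$$
This is a contradiction for small $\ep$ and large $a$.\endofproof

\stm{Lemma 7.3}{Let the flow be flat. For every special $y$ there is a unique formal series $U_y=\sum_\alpha U_{y,\alpha}(u)s^\alpha$, with coefficients bounded and holomorphic on $B$, such that
\begin{equation}\label{U}
U_{y,0}=S_y,\qquad U_y|_{X_x}=T_x+\con\quad\mbox{for every }x .
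\end{equation}
These series satisfy $U_{ye}=(U_y-\tau_e)\circ F_e^{-1}+\con$. If $U'_x$ are the twin series, then for special $y$ and $x$ the Taylor series of $U_y$ and $U'_x$ at $\pi(y,x)$ differ by a constant.}

\pf{Proof of Proposition 7.1} Take $\Xi$ from Lemma 7.2(a) for a small $\ep$, and discard repetitions of the same leaf. The points $a_x$, $x\in\Xi$, are then separated uniformly in $y$. Let $l_x$ be polynomials with $l_x(a_{x'})=\delta_{xx'}$. The change of variables
$$(s,u)\mapsto\Big(s,\ u+\sum_{x\in\Xi}l_x(u)(X_x(s)-a_x)\Big)$$
is the identity on $\{s=0\}$, and it turns these leaves into $\{u=a_x\}$. Use these coordinates on $|s|\le\rho$, with $\rho$ small. There $F_e^{-1}$ maps $\{u\in B\}$ into $\{u\in B'\}$. It multiplies $|s|$ by at most a constant $C_1$ which does not depend on $\Xi$.

Let $m_k(y)=\max_{1\le|\alpha|\le k}\rho^{|\alpha|}\sup_B|U_{y,\alpha}|$. Put $M_0=1$ and $M_k=1+\sup m_k(y)$, the supremum being over special $y$. Define $M'_k$ from the twin series.

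Let $x\in\Xi$ and $|\beta|\le|\alpha|/2\le k/2$. By Lemma 7.3, $\partial^\beta U_{y,\alpha}(a_x)/\beta!$ is a Taylor coefficient of the truncation of $U'_x$ at order $\lfloor k/2\rfloor$ transversally to $X_x$. By Cauchy's estimate it is at most $C^kM'_{\lfloor k/2\rfloor}$. So Lemma 7.2(a) gives
$$\sup_{B'}|U_{y,\alpha}|\le(\ep/\rho)^{|\alpha|}m_k(y)+C^kM'_{\lfloor k/2\rfloor},\qquad1\le|\alpha|\le k .$$
Truncate $U_y$ at order $k$, compose with $F_e^{-1}$ and apply Cauchy's estimate in $s$. This gives
$$m_k(ye)\le m_k(y)\sum_{j\ge1}(d_sC_1\ep)^j+C^kM'_{\lfloor k/2\rfloor}\le\tfrac12m_k(y)+C^kM'_{\lfloor k/2\rfloor}.$$
Apply this first around the loop $q$, and then along arbitrary words. We get $M_k\le C^kM'_{\lfloor k/2\rfloor}$, and likewise $M'_k\le C^kM_{\lfloor k/2\rfloor}$. By induction, $M_k\le C^{2k}$.

So for special $y$, the series $U_y$ converges on a neighbourhood of $Y_y$ of uniform size. There is $n_1$ such that this neighbourhood contains $Y_{y'}$ whenever $y'$ has the same last $n_1$ letters as $y$. By (\ref{U}),
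$$H(y',x)-H(y,x)=(U_y-S_{y'})(\pi(y',x)).$$
By flatness, the left side varies super-exponentially little on long cylinders of futures. By Lemma 7.2(b), the holomorphic function $U_y-S_{y'}$ on $Y_{y'}$ is constant. Hence $\Delta(y,y';x,x')=0$. Every word is the end of a special past, so $\osc(w)=0$ for $|w|\ge n_1$. In the full model this is joint integrability.\endofproof

\pf{Proof of Lemma 7.3} If two series satisfy (\ref{U}) for an open set of $x$, the lowest coefficient of their difference vanishes at all these $a_x$. So (Z) gives uniqueness, even among series with meromorphic coefficients. By (\ref{TS}), the formula for $U_{ye}$ preserves (\ref{U}). It is therefore enough to construct $U=U_{y_0}$.

Normalize the time functions so that $H(y_0,\cdot)=H(\cdot,x_0)=0$. By flatness, $H(yq^n,x)=O(e^{-an})$ for every $a$.

\medskip
{\it Step 1: expansions.} For fixed $y$, the functions $Y_n=Y_{yq^n}$ and $S_n=S_{yq^n}$ have asymptotic expansions $\sum\zeta^nn^lc_{\zeta,l}(u)$, to every exponential order, with coefficients holomorphic on $B$.

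Indeed, the graph transform along $q$ is a holomorphic map on a Banach space of bounded holomorphic pairs $(Y,S)$. Its derivative $A$ at the fixed point is compact, by Montel's theorem. An orbit $f_n$ converging exponentially to the fixed point satisfies $f_{n+1}=Af_n+O(|f_n|^2)$. An expansion of $f_n$ determines the nonlinear term to a strictly better exponential order. Since $A$ has only finitely many eigenvalues outside any disc, solving the linear recursion then improves the expansion of $f_n$.

\medskip
{\it Step 2: a meromorphic solution.} Let ${\cal M}$ be the field of quotients of holomorphic functions on $B$. Let $E$ be the space of ${\cal M}$-linear functionals on ${\cal M}[[s]]$ that involve only finitely many coefficients. Its dual is ${\cal M}[[s]]$.

For an index $i=(y,\zeta,l,\alpha)$, let $\omega_i(G)$ be the coefficient of $\zeta^nn^l$ in $Y_n(u)^\alpha G(Y_n(u),u)$. Let $\omega_i'(G)$ be the same coefficient in $S_n(u)Y_n(u)^\alpha G(Y_n(u),u)$. Both functionals belong to $E$.

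The $\omega_i$ span $E$. Otherwise they all vanish on some $G\ne0$. By (Z) and Baire's theorem, there is $x$ such that all coefficients of $G$ are holomorphic at $a_x$, and a lowest one does not vanish there. Then $G|_{X_x}\ne0$, while $G(\pi(yq^n,x))\sim0$ for all $y$. This contradicts the twin of Lemma 7.2(b).

For $\omega\in E$ with holomorphic coefficients, and a formal series $h(s)$, put
$$\langle\omega,h\rangle_x=(2\pi i)^{-d_u}\oint\omega\Big(h(s)\prod_j(u_j-X_{x,j}(s))^{-1}\Big)\,du,$$
where the integral is over a small torus centred at $a_x$. If $\omega$ has order at most $|\alpha|$, then $\langle\omega,s^\alpha\rangle_x=\omega(s^\alpha)(a_x)$.

For $\omega=c\,\omega_i$, with $c$ holomorphic, the integral is a coefficient in the expansion of a residue at the point $X_x\cap Y_n$. At this point $S_n$ and $T_x$ differ by $O(e^{-an})$ for every $a$. Hence
\begin{equation}\label{res}
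\langle c\,\omega_i',h\rangle_x=\langle c\,\omega_i,T_xh\rangle_x .
\end{equation}
Suppose that $\sum c_i\omega_i=0$, with $c_i$ holomorphic. By (\ref{res}), the top coefficients of $\sum c_i\omega_i'$ vanish at every $a_x$. By (Z), $\sum c_i\omega'_i=0$.

So $\omega_i\mapsto\omega'_i$ defines a linear map $\omega\mapsto\omega'$ of $E$, which commutes with multiplication by $s$. Define $U\in{\cal M}[[s]]$ by $\omega(U)=\omega'(1)$ for all $\omega\in E$. Then $\omega'(G)=\omega(UG)$. In particular, for every $y$,
\begin{equation}\label{UY}
U(Y_n(u),u)\ \mbox{ and }\ S_n(u)\ \mbox{ have the same expansion.}
\end{equation}
Taking $y=y_0$ gives $U_0=S_{y_0}$.

Fix $k$, and let $\omega^\alpha$ extract the coefficient of $s^\alpha$. Choose a holomorphic $c\ne0$ such that each $c\,\omega^\alpha$ with $|\alpha|\le k$ is a holomorphic combination of the $\omega_i$. If $c(a_x)\ne0$, then $U$ is holomorphic at $a_x$ up to order $k$. Multiples of $u_j-X_{x,j}(s)$ have zero residue, so (\ref{res}) gives $\langle c\,\omega^\alpha,U|_{X_x}-T_x\rangle_x=0$. Looking at a lowest non-zero term, we see that $U|_{X_x}=T_x$ up to order $k$.

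\medskip
{\it Step 3: there are no poles.} Transport $U$ along a long word on whose cylinder $c(a_x)\ne0$. This gives a special past for which (\ref{U}) holds up to order $k$, with coefficients holomorphic on $B$. Continue to the loop $q$, and then along $q^n$.

We check by induction on $j\le k$ that the coefficients of order $j$ stay bounded on $B$. By (\ref{U}) and the bounds on the lower coefficients, their values at the points $a_x$ are bounded. Apply Lemma 7.2(a) in its case $k=1$, with $\ep$ small depending on $j$. It shows that their supremum $m$ on $B$ becomes at most $m/2+C$ at each step.

By Montel's theorem, a limit as $n\to\infty$ solves (\ref{U}) for $y_0$ up to order $k$, with bounded holomorphic coefficients. By uniqueness it agrees with $U$ to that order. Since $k$ is arbitrary, $U$ satisfies (\ref{U}).

\medskip
{\it Step 4: matching.} By transport we may assume $y=y_0$. Use coordinates at $\pi(y_0,x)$ in which $X_x=\{u=0\}$. Both series restrict to $T_x+\con$ on $X_x$. So, after adjusting a constant, their difference vanishes on $X_x$. If it is not zero, let $D_l(s)$ be its part of lowest degree $l\ge1$ in $u$.

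At the point $p_n=\pi(y'q^n,x)$, the restriction of $U'_x$ to $Y_{y'q^n}$ has the same derivatives as $S_{y'q^n}$. By (\ref{UY}), the same holds for $U$ to every exponential order. Taking $l$ derivatives along this leaf gives $D_l(p_n)\sim0$ for every $y'$. This contradicts the twin of Lemma 7.2(b).\endofproof

\section{Proof of Theorem 1.3}

Equilibrium states have full support, so (iii) implies (ii).

Suppose that the flow is flat. By \cite{B2} we may choose a Markov model whose coding is one-to-one. Distinct cylinders of length $k$ are then at distance at least $ce^{-Ck}$. Define $r^{(k)}$ by evaluating $r$ at one point of each cylinder of length $k$. By (\ref{roof}), $|r-r^{(k)}|=O(e^{-ak})$ for every $a$. So $r^{(k+1)}-r^{(k)}$ extends to a smooth function on the transversals whose $C^l$-norm is $O(e^{-k})$ for every $l$.

Subtract from the return time the sum of these extensions over $k\ge n$. Then add a small locally constant function that makes the values of $r^{(n)}$ rational. For large $n$ this is realized by a $C^\infty$-small time change. All its periods lie in a discrete subgroup of $\R$, so it is not mixing. Thus (ii) implies (i).

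By Theorem 1.1, it remains to show that (NF) is open. Suppose that flat flows converge to a flow satisfying (NF). Fix a loop $q$ and an integer $j$, and put $D_n=\Delta(yq^n,y'q^n;q^nx,q^nx')$. Let $\sum p_i\zeta^i$ be the characteristic polynomial of the action of $\varphi\times\varphi'$ on $j$-jets at the fixed point. By (\ref{jet}) and the Cayley--Hamilton theorem,
$$\sum_ip_iD_{n+i}=O(\lambda^{jn}),$$
uniformly in $y,y',x,x'$ and in the flow. So the product of $f(z)=\sum D_nz^n$ with the reversed polynomial is uniformly bounded on $|z|\le\lambda^{-j}/2$.

For a flat flow $f$ is entire. The reversed polynomial has fixed degree and constant term $1$, so it is uniformly bounded below on some circle of radius between $\lambda^{-j}/4$ and $\lambda^{-j}/2$. Cauchy's estimate gives $|D_n|\le C(4\lambda^j)^n$, uniformly. This bound passes to the limit flow, and for large $j$ it contradicts Proposition 4.1.\endofproof

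\section{Appendix: Proof of Lemma 5.2}

The upper bound is the upper deviation bound. For the lower bound we adapt the stationary measure argument of Furstenberg and Kifer \cite{FK}, with fields of planes in place of vectors.

For every past $y$, let $\mu_y$ be the conditional law of the future. It depends continuously on $y$. It is equivalent, with uniformly bounded densities, to $\mu$ on the futures from the same vertex. The measure $\mu$ is the only invariant measure with these conditional laws. It is enough to find one past $\bar y$ such that for every $\ep>0$
\begin{equation}\label{one}
\mu_{\bar y}\{x:\|A^n(\bar y,x)\|\le e^{(\gamma-\ep)n}\}=O(e^{-cn}).
\end{equation}
Indeed, let $k=C_1n$ with $C_1$ large. Given $z$, replace its letters before time $-k$ by $\bar y$, changing boundedly many further letters to connect, and call the result $z'$. Then $A^n(z)-A^n(z')$ is negligible, and
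$$\|A^n(z')\|\ge\|A^{k+n}(\sigma^{-k}z')\|/\|A^k(\sigma^{-k}z')\|.$$
Now apply (\ref{one}) to the numerator and the upper deviation bound to the denominator, with $\ep\ll1/C_1$. The upper bound holds for a fixed past, because a change of past alters continuous Birkhoff sums by $o(k)$.

\medskip
{\it Step 1: slow vectors.} Fix $\gamma'<\gamma$ greater than all Lyapunov exponents other than $\gamma$. Call $v$ {\it slow} at $z$ if $\limsup n^{-1}\log|A^n(z)v|\le\gamma'$. For a.e. $z$ the slow vectors form the Oseledets space $E^-(z)$ complementary to the top one. We claim that for a.e. $x$, the pairs $(y,v)$ with $v$ not slow at $(y,x)$ form an open set which projects onto all pasts.

To see this, take Lyapunov norms along one regular orbit with future $x$. Changing the past perturbs the $n$-th matrix by $O(\lambda^n)$. So from some time on, the cone $|v^-|<|v^+|$ is invariant, and its vectors grow at a rate above $\gamma'$. A vector that never enters the cone after this time is slow. This proves the claim.

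\medskip
{\it Step 2: fields.} Apply Lemma 3.1 with the weights $\wedge^kA_e$. For a past $y$ and a function $\zeta(x)\in\wedge^k\R^D$ of the future, put
$$\|\zeta\|_{y,R}=\inf\{\|\omega\|_{\hh_R}:\ \eta_{x,h}(\omega)=h(\pi(y,x))\cdot\zeta(x)\mbox{ for all }x,h\}.$$
By (\ref{pair}), constant functions have finite norm. Taking the wedge product with a constant vector preserves finiteness. By Lemma 3.1 and weak compactness, the pairs $(y,\zeta)$ with $\|\zeta\|_{y,R}\le C$ form a compact set in the uniform topology.

An edge $e$ transports $(y,\zeta)$ to $(ye,\zeta_e)$, where $\zeta_e(x)=\wedge^kA^1(y,ex)\,\zeta(ex)$. Apply (\ref{ehr}) on the quotient of $\hh_R$ by the common kernel of the $\eta_{x,h}$. This gives
\begin{equation}\label{LY}
\|\zeta_e\|_{ye,R}\le\delta\|\zeta\|_{y,R}+C_R|\zeta|_\infty,
\end{equation}
uniformly in $y$.

A {\it $k$-field} over $y$ is a function $\zeta\not\equiv0$ with decomposable values and $\|\zeta\|_{y,R}<\infty$ for arbitrarily large $R$. It is {\it slow} if, for a.e. $x$ with $\zeta(x)\ne0$, the plane of $\zeta(x)$ consists of slow vectors. Let $k\ge0$ be the largest integer for which a slow $k$-field $\xi$ exists over some past. By Step 1, $k<D$.

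Choose a constant vector $v$ with $\zeta=\xi\wedge v\not\equiv0$. Transport both fields along a word on whose cylinder $\zeta$ does not vanish. We obtain a past $\bar y$ and nowhere vanishing fields $\xi,\zeta$ over it, with $\xi$ slow and the plane of $\xi$ inside that of $\zeta$.

\medskip
{\it Step 3: tightness.} Let $\zeta_i$ be the transport of $\zeta$ along the first $i$ letters of any $x$. Put $a_i=|\zeta_i|_\infty$, and let $b_i$ be the $R$-norm of $\zeta_i$, for an $R$ at which it is finite. Since $\zeta$ vanishes nowhere, there is $C_2$ independent of $R$ with $a_i\ge ce^{-C_2i}$ and $a_{i+1}\le e^{C_2}a_i$.

Put $m_i=\max(b_i,C_Ra_i/\delta)$. By (\ref{LY}), $b_{i+1}\le2\delta m_i$. So $m_{i+1}\le e^{C_2}m_i$ always, and $m_{i+1}\le2\delta m_i$ whenever $b_{i+1}>C_Ra_{i+1}/\delta$. Comparing with the lower bound for $a_n$, we see that the proportion of $i\le n$ with $b_i>C_Ra_i/\delta$ is at most $C/R+o(1)$. Similarly, the proportion with $a_{i+1}<e^{-t}a_i$ is at most $2C_2/t+o(1)$. The same holds for $\xi$.

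\medskip
{\it Step 4: a stationary limit.} Suppose that (\ref{one}) fails. Along a subsequence, the sets $E_n$ in it have measure $e^{-o(n)}$. Let the {\it state} $\varsigma_i$ consist of the past at time $i$ and the fields $\xi_i,\zeta_i$, normalized in the uniform norm. Let $\nu_n$ be the law of $(\varsigma_i,\sigma^ix)$, where $i$ is uniform in $[0,n)$ and $x$ has law $\mu_{\bar y}(\cdot\,|E_n)$.

By Step 3, a subsequence converges to a probability measure $\nu$. Almost every state of $\nu$ has finite norms for arbitrarily large $R$, so it consists of fields. By the last estimate of Step 3, normalized transport is defined and continuous $\nu$-a.e. Hence it preserves $\nu$.

The relative entropy of $\mu_{\bar y}(\cdot\,|E_n)$ with respect to $\mu_{\bar y}$ is $o(n)$. By the chain rule and Pinsker's inequality, the conditional law of $x$ under $\nu$, given the state $(y,\xi,\zeta)$, is $\mu_y$. So $\nu$ projects to $\mu$ and describes a stationary Markov chain. By martingale convergence and stationarity, every invariant event has conditional probability $0$ or $1$ given the state.

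The event $\zeta(x)=0$ is invariant. Its conditional probability is less than $1$, because $\zeta$ is continuous and non-zero. So it is null, and the same holds for $\xi$. The field $\xi$ is slow almost surely, since this condition is closed by Step 1. The event that $\zeta(x)$ spans a slow plane is also invariant. If it had positive probability there would be a slow $(k+1)$-field, contrary to the choice of $k$. So almost surely the plane of $\xi(x)$ lies in $E^-$, and that of $\zeta(x)$ does not.

Let $f$ be the logarithm of the one-step expansion on the quotient of these two planes. It is bounded and $\nu$-a.e. continuous. The quotient line grows at least as fast as a non-zero vector of $\R^D/E^-$, so $\int f\,d\nu\ge\gamma$. On the other hand, the sum of $f$ over $n$ steps is at most $\log\|A^n(\bar y,x)\|$, so $\int f\,d\nu_n\le\gamma-\ep$. This contradiction proves (\ref{one}).\endofproof

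\end{document}
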